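# LAGRANGIAN CONVEXITY, CLOSED CHARACTERISTICS AND SYMPLECTIC CAPACITY

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

We show that the Lagrangian potential theory of Harvey and Lawson controls Hamiltonian dynamics. On any Gromov manifold, a boundary of sufficiently large Lagrangian curvature carries a short closed characteristic. The method gives the Weinstein–Moser theorem on an arbitrary symplectic manifold, for any compact set of minima at which the linearized flow has a non-zero frequency. In particular, the existence part of the generalized Weinstein–Moser conjecture holds with no hypothesis on the first Chern class.

In $\mathbf C^n$ every strictly Lagrangian convex boundary carries a closed characteristic, although it need not be of contact type. If its Lagrangian curvature is at least that of a sphere of radius $R$, the enclosed domain has Hofer–Zehnder capacity at most $\pi R^2$, with equality only for the ball. A sharp capacity bound also holds on closed Kähler–Einstein manifolds.

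**TABLE OF CONTENTS**

1. Introduction.
2. Lagrangian Traces and the Maslov Index.
3. Closed Characteristics on Gromov Manifolds.
4. The Weinstein–Moser Theorem.
5. Boundaries of Large Lagrangian Curvature.
6. Capacity on Kähler–Einstein Manifolds.
7. Lagrangian Convex Domains in $\mathbf C^n$.

## 1. Introduction.

This paper applies the Lagrangian potential theory of Harvey and Lawson [HL] to Hamiltonian dynamics and symplectic topology. A use of this kind was one of their stated reasons for building the theory. The theorems of [HL] all refer to a metric. The periodic orbits and capacities studied here depend on the symplectic form alone.

The setting is a *Gromov manifold*, that is, a symplectic manifold $(X,\omega)$ of dimension $2n$ with a compatible metric. A smooth function $u$ is *strictly Lag-psh* if $\operatorname{tr}_W\operatorname{Hess}u>0$ for every Lagrangian tangent plane $W$. For a domain $\Omega$, let $\kappa(x)$ be the least trace of the inward second fundamental form of $\partial\Omega$ on a Lagrangian plane tangent to $\partial\Omega$ at $x$. We call $\kappa$ the *Lagrangian curvature*. Strict Lagrangian convexity of the boundary means $\kappa>0$.

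Our starting point is that $\operatorname{tr}_W\operatorname{Hess}u$ is the speed at which the Hamiltonian flow of $u$ turns the phase of $W$, up to a first order term which vanishes on Kähler manifolds. Lagrangian convexity therefore forces long periodic orbits to have large Maslov index, much as positive Ricci curvature forces long geodesics to have large Morse index.

The first result is a theorem of Bonnet–Myers type (Theorem 5.1). Each compact subset of a Gromov manifold has a constant $C$ such that the boundary of any domain in it with $\min\kappa>C$ carries a closed characteristic of
$$\text{length}\ \le\ \frac{2\pi n}{\min\kappa-C}.\tag{1.1}$$
Nothing is assumed about $c_1(X)$, about $X$ at infinity, or about contact type.

The second result concerns a Hamiltonian $H$ near a compact set $M$ of minima. When $M$ is a non-degenerate point, Weinstein [W₁] and Moser [Mo] found periodic orbits on every nearby level. The generalized Weinstein–Moser conjecture (see [K], [Gi₂]) predicts the same when $M$ is a symplectic Morse–Bott minimum. The best earlier results known to us are these.

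- Ginzburg and Gürel [GG] proved existence when $c_1(X)$ is a non-zero multiple of $[\omega]$, or when $c_1(X)=0$ and $M$ is spherically rational.
- Usher [U₂] proved it when $c_1(X)|_M=0$ in real cohomology.
- For nowhere coisotropic $M$ in an aspherical manifold, Gürel [Gü] obtained orbits on almost every nearby level.
- Assenza [A] obtained orbits on every low level of a nowhere vanishing magnetic field.

Theorem 4.1 gives an orbit on *every* low regular level, in *any* symplectic manifold, provided only that the kernel of $\operatorname{Hess}H$ is nowhere coisotropic along $M$. The set $M$ need not be a manifold. We do not address the conjectured number of orbits.

In $\mathbf C^n$, closed characteristics exist on convex [W₂], star-shaped [R] and contact type [V₂] hypersurfaces, but not on all compact hypersurfaces [Gi₁], [He]. We show that they exist on all strictly Lagrangian convex ones (Theorem 7.1). Moreover, if $\kappa\ge n/R$ and $\Omega$ has inradius $r$, then
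$$c_{HZ}(\Omega)\ \le\ \pi r(2R-r)\ \le\ \pi R^2,\tag{1.2}$$
and $c_{HZ}(\Omega)=\pi R^2$ only for a round ball (Theorem 7.2). Such domains can have arbitrarily large volume.

Both statements come from a theorem on closed Kähler–Einstein manifolds (Theorem 6.1). It also shows that a domain with a strictly Lag-psh defining function contains no Lagrangian with non-zero Floer cohomology. This is the symplectic counterpart of the fact that it contains no compact minimal Lagrangian [HL, (9.2)].

Several ingredients are borrowed. The variation of the phase is classical (cf. [TY]), and in $\mathbf C^2$ it was expressed through the second fundamental form in [CE]. The idea of bounding a period by an index is from [GG]; compare [BT] and [A]. The passage from a $C^0$-small isotopy to a cotangent bundle goes back to [W₃]. The use of action against index in Section 6 is in the spirit of [EP].

The new step is the choice of test Hamiltonian. It has a fixed finite slope throughout the interior of $\Omega$, and Lagrangian convexity pushes all its interior orbits out of the relevant range of indices. On a thin domain its flow is $C^0$-small, which is why no topological hypothesis is needed.

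## 2. Lagrangian Traces and the Maslov Index.

Let $(X,\omega,J)$ be a connected Gromov manifold, with metric $\langle v,w\rangle=\omega(v,Jw)$ and Levi-Civita connection $\nabla$. The Hamiltonian vector field of $H$ is $V_H=J\nabla H$, with flow $\varphi_H^t$.

A **domain** is a connected, relatively compact open set with non-empty smooth boundary. A **defining function** for $\Omega$ is smooth near $\overline\Omega$, negative in $\Omega$, and vanishes with non-zero gradient on $\partial\Omega$. A **closed characteristic** is a periodic orbit of $V_u$ on $\partial\Omega$, for a defining function $u$. It may be multiply covered.

**Definition 2.1.** The **tangential Lagrangian trace** of $u$ is
$$\Lambda_u(x)\equiv\min\{\operatorname{tr}_W\operatorname{Hess}u:\ W\subset\ker du_x\ \text{ is Lagrangian}\}.$$

Every hyperplane contains a Lagrangian plane, and at a critical point all Lagrangian planes compete. Thus $\Lambda_u>0$ if $u$ is strictly Lag-psh. If $G'>0$, then $\Lambda_{G(u)}=G'(u)\Lambda_u$. For a defining function one has $\Lambda_u=\kappa|\nabla u|$ on $\partial\Omega$ (see [HL, §10]).

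### The Phase

The **phase** of a Lagrangian plane in $\mathbf C^n$ with basis $v_1,\dots,v_n$ is $\theta=\arg\det_{\mathbf C}(v_1,\dots,v_n)$, taken modulo $\pi$. Along a path of planes we lift it continuously to $\mathbf R$.

Fix a unitary connection $\nabla'$ on $(TX,J)$, and write the curvature of $\Lambda^n_{\mathbf C}TX$ as $-i\rho$. Then $[\rho]=2\pi c_1(X)$. When $X$ is Kähler we take $\nabla'=\nabla$, and $\rho$ is the Ricci form.

**Proposition 2.2.** *There is a vector $\beta(W)\in T_xX$, depending smoothly on the Lagrangian plane $W\subset T_xX$ and vanishing in the Kähler case, with the following property. For any Hamiltonian $H$, the phase of $W_t=d\varphi_H^t(W)$ in a $\nabla'$-parallel unitary frame satisfies*
$$\dot\theta=\operatorname{tr}_{W_t}\operatorname{Hess}H+\langle\beta(W_t),\nabla H\rangle.\tag{2.1}$$

**Proof.** A vector $v(t)$ carried by the flow satisfies $\nabla_tv=\nabla_vV_H$. Hence $\nabla'_tv=Mv$, where
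$$Mv=J(\operatorname{Hess}H)v+(\nabla_vJ)\nabla H+(\nabla'-\nabla)_{J\nabla H}\,v.$$
At a given time choose an orthonormal basis $e_j$ of $W_t$. It is a unitary basis of the tangent space, so differentiating the determinant gives $\dot\theta=\sum_j\langle Me_j,Je_j\rangle$. The first term of $M$ contributes the trace in (2.1). The other two are linear in $\nabla H$ and vanish in the Kähler case. ∎

### The Mean Index

Let $\Phi(t)$, $0\le t\le1$, be a path of symplectic matrices with $\Phi(0)=I$, continued by $\Phi(t+1)=\Phi(t)\Phi(1)$. We use the following facts from [SZ] and [BG]. The **mean index**
$$\hat\mu(\Phi)=\lim_{k\to\infty}\frac{\theta(\Phi(k)W)-\theta(W)}{\pi k}$$
is independent of the Lagrangian plane $W$ and continuous in $\Phi$. If $\Phi(1)-I$ is invertible, the Conley–Zehnder index $\mu(\Phi)$ is defined, and
$$|\mu(\Phi)-\hat\mu(\Phi)|\le n.\tag{2.2}$$
With our normalization, a non-degenerate critical point of Morse index $k$ of a $C^2$-small function has $\mu=n-k$.

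A **capped orbit** $\bar x=(x,D)$ is a 1-periodic orbit $x$ of a Hamiltonian which is 1-periodic in time, together with a disc $D$ spanning $x$. Trivializing $TX$ over $D$ defines $\hat\mu(\bar x)$, and also $\mu(\bar x)$ if $x$ is non-degenerate. Let $\operatorname{Rot}(x)$ be the time average of (2.1) along $x$ over $[0,\infty)$.

**Proposition 2.3.** *For every capped orbit,*
$$\pi\hat\mu(\bar x)=\operatorname{Rot}(x)+\int_D\rho.\tag{2.3}$$
*In particular, $\operatorname{Rot}(x)$ exists, is independent of $W$, and is continuous under $C^2$-convergence of Hamiltonians and convergence of orbits.*

**Proof.** In each period, the determinant of a parallel frame turns through the angle $\int_D\rho$ relative to a trivialization over $D$. ∎

This is the analogue for orbits of the formula in [CG] for loops on a Lagrangian submanifold.

**Corollary 2.4.** *Let $x$ be a contractible 1-periodic orbit of $H=G(u)$, and suppose $T\equiv G'(u(x))\ge0$. If $|\beta|\le b$ along $x$, then*
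$$\operatorname{Rot}(x)\ \ge\ \int_0^T\big(\Lambda_u-b|\nabla u|\big)\big(\varphi_u^t(x(0))\big)\,dt.\tag{2.4}$$

**Proof.** Choose $W\subset\ker du$. The flow preserves $u$, so $W_t\subset\ker du$ for all $t$. Therefore $\operatorname{tr}_{W_t}\operatorname{Hess}H=T\operatorname{tr}_{W_t}\operatorname{Hess}u\ge T\Lambda_u$. Now use (2.1) and $x(t)=\varphi_u^{Tt}(x(0))$. ∎

Note that $G''$ plays no role, and that constant orbits are included.

## 3. Closed Characteristics on Gromov Manifolds.

We first produce an orbit of bounded index for any Hamiltonian with small gradient. Let $B$ be a closed connected manifold of dimension $2n$. Let $\Gamma_t=\psi_t(B)$ be the image of the zero section under a Hamiltonian isotopy of $T^*B$. Three known facts are needed.

**(G1)** ([LS], [Si], [T₁].) There is a smooth family $S_t:B\times\mathbf R^N\to\mathbf R$ of generating functions for $\Gamma_t$, quadratic at infinity, with $S_0$ a non-degenerate quadratic form on $\mathbf R^N$. Let $q$ be the index of $S_0$. The critical points of $S_1$ correspond to the points of $\Gamma_1\cap B$.

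**(G2)** ([V₃].) The minimax values $c_-\le c_+$ of $S_1$, attached to the classes of a point and of $B$, are critical values depending continuously on $S_1$. They coincide only if $\Gamma_1=B$. If $S_1$ is a Morse function, they are attained at critical points of index $q$ and $q+2n$.

**(G3)** ([V₁], [T₂].) Suppose $\Gamma_1$ meets $B$ transversally at $\psi_1(p)$, and the path $\psi_t(p)$ lies over a chart of $B$. Then the corresponding critical point has index $q+n\pm m$. Here $m$ is the Maslov index [RS] of the path of tangent planes to $\Gamma_t$ at $\psi_t(p)$, relative to the horizontal planes of the chart. The sign depends only on conventions.

A sufficiently short loop in a compact set bounds a **small disc**, namely its cone in normal coordinates. The area of this disc is at most the square of the length of the loop.

**Lemma 3.1.** *For each compact $X_0\subset X$ there is $r_0>0$ with the following property. Suppose $H$ is supported in $X_0$, $|\nabla H|\le r_0$, and $\varphi_H^1\ne\mathrm{id}$. Then $H$ has a 1-periodic orbit $x$, other than a constant orbit on which $H=0$, such that $|\hat\mu(\bar x)|\le2n$ for the small disc.*

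**Proof.** If $X$ is compact, put $X_1=B=X$. Otherwise let $X_1$ be the closure of a domain containing $X_0$, and let $B$ be its double. Identify a neighborhood of the diagonal over $X_1$ in $(X\times X,-\omega\oplus\omega)$ symplectically with a neighborhood of the zero section in $T^*X_1\subset T^*B$.

For small $r_0$ the graphs of $\varphi_H^t$, $0\le t\le1$, stay in this neighborhood and agree with the zero section near $\partial X_1$. Extending them by the zero section gives closed Lagrangians $\Gamma_t\subset T^*B$. They are moved by the Hamiltonian $(y,y')\mapsto H(y')$, suitably cut off. Thus (G1)–(G3) apply, and $\Gamma_1\ne B$.

Call $p\in B$ *idle* if $p\notin X_1$, or if $H$ and $dH$ both vanish at $p$. An idle point lies on every $\Gamma_t$, and the Hamiltonian vanishes there. By the Hamilton–Jacobi equation, the critical value of $S_t$ at an idle point has a $t$-derivative which does not depend on the point. Hence all idle points lie on a single critical level of $S_1$. By (G2), one of the values $c_\pm$ is different from this level. Call it $c$.

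Replace $S_t$ by $S_t+th$, where $h$ is a generic $C^\infty$-small function on $B$. The minimax value corresponding to $c$ is then attained at a non-degenerate critical point of index $q$ or $q+2n$. By (G3), this point has $|m|=n$. As $h\to0$, a subsequence of these points converges to a critical point of $S_1$ at level $c$. It corresponds to a 1-periodic orbit $x$ which is not idle.

For small $r_0$ the orbit and its small disc lie in a Darboux chart. Consider the planes parallel to the diagonal in this chart, and the horizontal planes in (G3). These two fields of Lagrangian planes agree along the diagonal, so near the diagonal they are homotopic relative to it. Our paths begin and end on the diagonal. Hence either field may be used to compute $m$.

For small $h$, the tangent planes in (G3) are the graphs of a path $\Phi_h$ of symplectic matrices, which converges to the linearized flow along $x$. By [RS], $m=\pm\mu(\Phi_h)$. So $|\hat\mu(\Phi_h)|\le2n$ by (2.2), and we let $h\to0$. ∎

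We now come to the basic existence theorem.

**THEOREM 3.2.** *For each compact subset $X_0$ of a Gromov manifold there is a constant $C_0$ with the following property. Let $\Omega\subset X_0$ be a domain with defining function $u$, and suppose that*
$$\Lambda_u\ge a\quad\text{and}\quad|\nabla u|\le\eta\quad\text{on }\overline\Omega,\qquad\text{where } a>C_0\eta.$$
*Then $V_u$ has a periodic orbit on $\partial\Omega$ of period at most $2\pi n/(a-C_0\eta)$.*

**Proof.** Take $r_0$ from Lemma 3.1. Let $x$ be a 1-periodic orbit in $\Omega$ of a Hamiltonian $G(u)$, with $T=G'(u(x))\ge0$ and $T\eta\le r_0$. Its length is at most $T\eta$, so its small disc has area at most $r_0T\eta$. By (2.3) and (2.4),
$$\pi\hat\mu(\bar x)\ \ge\ T(a-C'\eta),\tag{3.1}$$
where $C'$ depends only on $X_0$. Set
$$C_0=C'+1+\frac{2\pi n}{r_0},\qquad T_0=\frac{2\pi n}{a-(C'+1)\eta}.$$
Then $T_0\eta<r_0$ and $T_0(a-C'\eta)>2\pi n$.

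Given a small $\delta>0$, choose a smooth function $G$ such that
$$G=0\ \text{ on }[0,\infty),\qquad 0<G'\le T_0\ \text{ on }(-\infty,0),\qquad G'=T_0\ \text{ on }(-\infty,-\delta].$$
Let $H=G(u)$ in $\Omega$ and $H=0$ elsewhere. Then $|\nabla H|\le r_0$. Points of $\Omega$ very near $\partial\Omega$ move along $V_u\neq0$ for a short positive time, so $\varphi_H^1\ne\mathrm{id}$.

Lemma 3.1 gives an orbit $x$ in $\Omega$ with $\hat\mu(\bar x)\le2n$. By (3.1), $G'(u(x))\ne T_0$. Hence $-\delta<u(x)<0$, and $x$ is a reparametrized periodic orbit of $V_u$ with period in $(0,T_0]$.

Now let $\delta\to0$. Since $V_u\ne0$ near $\partial\Omega$, the periods are bounded away from zero. A subsequence of the orbits therefore converges to a periodic orbit on $\partial\Omega$ of period at most $T_0$. Finally, $T_0\le2\pi n/(a-C_0\eta)$. ∎

## 4. The Weinstein–Moser Theorem.

Harvey and Lawson call a submanifold *free* if it has no Lagrangian tangent planes, and they surround such submanifolds by Lagrangian convex domains [HL, §9]. A subspace contains a Lagrangian plane exactly when it is coisotropic. So "free" means "nowhere coisotropic", and this leads to the following theorem.

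**THEOREM 4.1.** *Let $H\ge0$ be a smooth function on an open subset of an arbitrary symplectic manifold, and suppose $M=\{H=0\}$ is compact and non-empty. Assume that $\ker\operatorname{Hess}_xH$ is not coisotropic at any $x\in M$. Then there are $\epsilon_0,T>0$ such that for every regular value $\epsilon\in(0,\epsilon_0)$ the level $\{H=\epsilon\}$ carries a non-constant contractible periodic orbit of period at most $T$. These orbits lie arbitrarily near $M$ as $\epsilon\to0$.*

**Proof.** Choose any compatible $J$. At $x\in M$ the Hessian is non-negative, so its trace on a Lagrangian plane $W$ vanishes only if $W\subset\ker\operatorname{Hess}_xH$. This is excluded by hypothesis. Hence $M$ has a compact neighborhood $X_0$ on which $\operatorname{tr}_W\operatorname{Hess}H\ge a>0$ for all Lagrangian $W$.

For small regular $\epsilon$, let $\Omega$ be a component of $\{H<\epsilon\}\cap X_0$. Its closure lies in the interior of $X_0$. Its boundary is non-empty, because $H$ has no local maximum in $X_0$. As $\epsilon\to0$ these domains approach $M$, so $\eta=\max_{\overline\Omega}|\nabla H|\to0$.

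Theorem 3.2 applies to $u=H-\epsilon$ as soon as $C_0\eta<a/2$. It gives an orbit of period at most $T=4\pi n/a$. The length of this orbit is at most $T\eta$, so it is contractible. ∎

**Remark 4.2.** For $A\ge0$, the matrices $JA$ and $A^{1/2}JA^{1/2}$ have the same eigenvalues. The second is skew, and it vanishes exactly when $\ker A$ is coisotropic. So the hypothesis says only that the linearized vector field has at least one non-zero eigenvalue at each point of $M$.

**Corollary 4.3.** *Suppose $H$ has a Morse–Bott minimum along a closed symplectic submanifold of positive codimension in any symplectic manifold. Then every sufficiently low level carries a contractible periodic orbit, and the periods are uniformly bounded.*

**Proof.** A proper symplectic subspace is not coisotropic, and near a Morse–Bott minimum all low levels are regular. ∎

**Example 4.4.** Let $Q$ be a closed Riemannian manifold. Twist the symplectic form of $T^*Q$ by a closed 2-form $\sigma$, and let $H=\frac12|p|^2+U(q)$ with $\min U=0$. Theorem 4.1 applies if, at each zero of $U$, either $\sigma\ne0$ or $\operatorname{Hess}U\ne0$. For $U\equiv0$ this gives the orbits found in [A].

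**Note 4.5.** The hypothesis cannot be dropped. Give $\mathbf R^4/\mathbf Z^4$ a constant symplectic form whose characteristics on $\{x_4=0\}$ are not closed (Zehnder's example, see [HZ]). Then $H=1-\cos2\pi x_4$ has a Morse–Bott minimum, and no regular level carries a periodic orbit.

## 5. Boundaries of Large Lagrangian Curvature.

We now replace the hypothesis of Theorem 3.2 by a condition on the boundary alone.

**THEOREM 5.1.** *For each compact subset $X_0$ of a Gromov manifold there is a constant $C$ with the following property. If $\Omega\subset X_0$ is a domain with $\kappa\ge\kappa_0>C$ on $\partial\Omega$, then $\partial\Omega$ carries a closed characteristic of length at most $2\pi n/(\kappa_0-C)$.*

The proof uses a smoothing of the distance function, adapted from the study of $p$-convex boundaries in [Sh] and [Wu]. Case (ii) of the lemma is for Section 7. Write $d=\operatorname{dist}(\cdot,\partial\Omega)$.

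**Lemma 5.2.** *Consider the following two cases.*

(i) *$\Omega\subset X_0$ and $\kappa\ge\kappa_0$. Put $k(t)\equiv\kappa_0-C_1$, for a suitable constant $C_1$ depending only on $X_0$.*

(ii) *$\Omega\subset\mathbf C^n$, $\kappa\ge n/R$, and $\max_\Omega d<R$. Put $k(t)\equiv n/(R-t)$.*

*In either case, for each $\epsilon>0$ there is a defining function $u$, equal to $-d$ near $\partial\Omega$, such that on $\overline\Omega$*
$$|u+d|\le\epsilon,\qquad|\nabla u|\le1+\epsilon,\qquad\Lambda_u\ge k(d)-\epsilon.$$

**Proof.** *Step 1: support functions.* Given $y\in\Omega$, let $\gamma$ be a shortest geodesic from $\partial\Omega$ to $y$, parametrized by arc length and starting at $p$. Fix a small $\delta>0$. Take a piece of hypersurface $\Sigma$ through $p$, disjoint from $\Omega$, whose inward second fundamental form at $p$ is that of $\partial\Omega$ minus $\delta I$.

By comparison of index forms, $\Sigma$ has no focal point on $\gamma$, including at $y$. Let $v_y$ be minus the distance from $\Sigma$, measured along normal geodesics near $\gamma$. It is smooth near $y$, with $|\nabla v_y|=1$. These geodesics must meet $\partial\Omega$, so $v_y\le-d$ near $y$, with equality at $y$.

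Along $\gamma$, the Hessian $S$ of $v_y$ satisfies the Riccati equation $S'=S^2+\mathcal R$, where $\mathcal R=R(\cdot,\dot\gamma)\dot\gamma$. The set of shortest geodesics is compact, so $|S(y)|$ is bounded independently of $y$. The bound depends on $\Omega$ and $\delta$.

Let $W\perp\dot\gamma$ be a Lagrangian plane at $y$. Along $\gamma$ there is a unitary connection which makes $\dot\gamma$ parallel and differs from $\nabla$ by a tensor bounded in terms of $X_0$. Transport an orthonormal basis $e_j$ of $W$ with it, and put $\tau=\sum\langle Se_j,e_j\rangle$. At $p$ the $e_j$ span a Lagrangian plane tangent to $\partial\Omega$, so $\tau(0)\ge\kappa(p)-n\delta$. Also
$$\tau'=\sum_j\Big(|Se_j|^2+\langle\mathcal Re_j,e_j\rangle+2\langle Se_j,\nabla_te_j\rangle\Big).$$

In case (i), completing the square bounds $\tau'$ from below in terms of $X_0$. The length of $\gamma$ is also bounded in terms of $X_0$, and these two bounds determine $C_1$. In case (ii) we have $\tau'\ge\tau^2/n$. In both cases, if $\delta$ is small enough,
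$$\Lambda_{v_y}(y)\ge k(d(y))-\epsilon/4\qquad\text{for all }y\in\Omega.$$

*Step 2: all Lagrangian planes.* A Lagrangian plane nearly orthogonal to $\nabla v_y$ is close to one exactly orthogonal to it. On the remaining planes, $dv_y\otimes dv_y$ has trace bounded away from zero. Hence there is a large $K$, independent of $y$, such that
$$\operatorname{tr}_W\big(\operatorname{Hess}v_y+K\,dv_y\otimes dv_y\big)\ge k(d(y))-\epsilon/2$$
for every Lagrangian plane $W$ at $y$.

Put $w=e^{-Kd}$. At each $y$ it is touched from below by $w_y=e^{Kv_y}$. These functions have uniformly bounded Hessians at their points of contact, so $w$ is semiconvex. They satisfy
$$\operatorname{tr}_W\operatorname{Hess}w_y\ge Kw\,\big(k(d)-\epsilon/2\big)\quad\text{at }y.\tag{5.1}$$

*Step 3: smoothing.* Form the Riemannian convolution [GW]
$$w^\sigma(x)=\int_{T_xX}w(\exp_x\sigma\xi)\,\chi(|\xi|)\,d\xi,$$
where $\chi$ is a standard mollifier. On compact subsets of $\Omega$ it is smooth for small $\sigma$. As $\sigma\to0$ it converges to $w$ uniformly, and in $C^2$ wherever $w$ is smooth. Moreover $|\nabla w^\sigma|\le Kw+o(1)$.

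Let $e_j$ be an orthonormal basis of a Lagrangian plane $W$ at $x$. Transport $\xi$ parallel along the geodesic in the direction $e_j$ and apply $\exp(\sigma\,\cdot)$. This gives $n$ curves $c_j$ through $y=\exp_x\sigma\xi$. Their velocities at $y$ are within $O(\sigma)$ of an orthonormal basis of a Lagrangian plane, and their accelerations are $O(\sigma)$. By (5.1),
$$\liminf_{t\to0}\sum_j\frac{w(c_j(t))+w(c_j(-t))-2w(y)}{t^2}\ \ge\ Kw(y)\big(k(d(y))-\epsilon/2\big)-O(\sigma).$$
Semiconvexity bounds these quotients from below. By Fatou's lemma, $w^\sigma$ satisfies (5.1) up to $o(1)$.

Near $\partial\Omega$, the function $w$ is smooth and satisfies (5.1) itself. Join $w$ to $w^\sigma$ there by a fixed cut-off, call the result $\tilde w$, and put $u=K^{-1}\log\tilde w$. If $W\subset\ker du$, then $\operatorname{tr}_W\operatorname{Hess}u=\operatorname{tr}_W\operatorname{Hess}\tilde w/(K\tilde w)$. So $u$ has the required properties when $\sigma$ is small. ∎

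**Proof of Theorem 5.1.** Apply Theorem 3.2 to the function given by Lemma 5.2(i) with $\epsilon=1$, taking $a=\kappa_0-C_1-1$ and $\eta=2$. Since $|\nabla u|=1$ on $\partial\Omega$, the period equals the length. Thus $C=C_1+1+2C_0$ will do. ∎

**Note 5.3.** The constant $C$ cannot be taken to be zero on all Gromov manifolds. Let $\nu$ be the outward normal and $s$ the signed distance to $\partial\Omega$. Near $\partial\Omega$, multiply the length of $J\nu$ by $e^{Ks}$ and the length of $\nu$ by $e^{-Ks}$. The new metric is compatible with $\omega$. Every tangential Lagrangian plane contains $J\nu$, so $\kappa$ increases by $K$. Hence the aperiodic hypersurfaces of [Gi₁] and [He] are strictly Lagrangian convex for some Gromov metric.

## 6. Capacity on Kähler–Einstein Manifolds.

In this section $X$ is a closed Kähler manifold with $\rho=\lambda\omega$ for a constant $\lambda$. Flat tori and Calabi–Yau manifolds are included. Let $N$ be the least positive value of $c_1$ on $\pi_2X$, with $N=\infty$ if there is none.

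The action of a capped orbit is $\int_D\omega-\int_0^1H_t(x(t))\,dt$. Gluing a sphere $A$ to $D$ adds $\omega(A)$ to the action and $2c_1(A)$ to $\mu$.

We use the spectral invariant $c(H)$ of the fundamental class ([Sc], [O], [FOOO]). The usual signs are recovered by replacing $H_t$ with $-H_{1-t}$. It has the following properties.

**(S1)** $c(0)=0$ and $|c(H)-c(K)|\le\sup|H-K|$. If $H\le K$, then $c(H)\ge c(K)$.

**(S2)** ([U₁].) If $H$ is non-degenerate, then $c(H)$ is the action of a capped orbit with $\mu=n$.

**(S3)** ([U₃].) The Hofer–Zehnder capacity [HZ] satisfies $c_{HZ}(\Omega)\le c(\Omega)$, where $c(\Omega)$ is the supremum of $c(K)$ over autonomous $K\le0$ with compact support in $\Omega$.

Recall that if a ball of radius $r$ embeds symplectically in $\Omega$, then $\pi r^2\le c_{HZ}(\Omega)$.

**THEOREM 6.1.** *Let $\Omega\subset X$ be a domain with a defining function $u$ such that $\Lambda_u\ge1$ on $\overline\Omega$. Put $m=-\min_\Omega u$.*

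(a) *One has*
$$c_{HZ}(\Omega)\ \le\ c(\Omega)\ \le\ 2\pi n\,\frac{1-e^{-\lambda m}}{\lambda},\tag{6.1}$$
*where the right side means $2\pi nm$ when $\lambda=0$.*

(b) *Suppose $\lambda\le0$, or suppose $\lambda>0$ and $c(\Omega)<2\pi N/\lambda$. Then $\partial\Omega$ carries a closed characteristic $\gamma$, contractible in $X$, with*
$$\int_\gamma\kappa\,ds+\lambda\,c(\Omega)\ \le\ 2\pi n.\tag{6.2}$$
*If $\omega(\pi_2X)$ is discrete, then $\gamma$ bounds a disc of symplectic area $c(\Omega)$.*

After scaling, the hypothesis holds for every strictly Lag-psh defining function. This is the class of domains on which [HL, §11] solves the Dirichlet problem. By (a), the extra condition in (b) is automatic when $N\ge n$, for example on $\mathbf{CP}^n$. For $n=1$, (6.2) corresponds to the Gauss–Bonnet formula.

**Lemma 6.2.** *Suppose $H_j\to H$ in $C^\infty$, with $H$ autonomous. Let $\bar x_j$ be non-degenerate capped orbits of $H_j$ with $\mu=n$, whose actions tend to $\alpha$. Then a subsequence of the $x_j$ converges to a 1-periodic orbit $x$ of $H$, and*
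$$\operatorname{Rot}(x)+\lambda\big(\alpha+H(x)\big)\le2\pi n.\tag{6.3}$$
*If $x\subset\Omega$, and $H=G(u)$ in $\Omega$ with $G'\ge0$, then*
$$G'(u(x))+\lambda G(u(x))\le2\pi n-\lambda\alpha.\tag{6.4}$$

**Proof.** A convergent subsequence exists by the Arzelà–Ascoli theorem. By (2.2) and (2.3), $\operatorname{Rot}(x_j)+\lambda\int_{D_j}\omega\le2\pi n$. Since $\int_{D_j}\omega\to\alpha+H(x)$ and $\operatorname{Rot}$ is continuous, (6.3) follows. By (2.4) with $b=0$, we have $\operatorname{Rot}(x)\ge G'(u(x))$, which gives (6.4). ∎

The left side of (6.4) suggests the test functions. For a smooth non-increasing $g\ge0$ which vanishes on $[0,\infty)$, set
$$G_g(s)=-\int_s^0e^{\lambda(t-s)}g(t)\,dt.$$
Then $G_g\le0$ and $G_g'+\lambda G_g=g$. Also $G_g'\ge0$; when $\lambda<0$ this uses the monotonicity of $g$. On $[-m,0]$ we have
$$G_g\ge-E\sup g,\qquad\text{where } E\equiv(e^{\lambda m}-1)/\lambda,$$
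with $E=m$ if $\lambda=0$.

**Proof of Theorem 6.1(a).** The right side of (6.1) is the number $b_0$ solving $(2\pi n-\lambda b_0)E=b_0$. Suppose $c(K)>b_0$ for some $K\le0$ supported in $\Omega$.

Choose $b\in(b_0,c(K))$ close to $b_0$. Since $1+\lambda E>0$, we have $0<(2\pi n-\lambda b)E<b$. So there are $T,\delta>0$ with
$$TE<b-2\delta,\qquad c(K)>b+2\delta,\qquad T>2\pi n-\lambda\alpha\ \text{ whenever }|\alpha-b|\le\delta.$$

Choose $\epsilon>0$ with $\operatorname{supp}K\subset\{u\le-3\epsilon\}$. Take functions $g_0,g_1$ as above, such that $g_0=T$ on $(-\infty,-\epsilon]$ and $g_1(s)>0$ exactly when $s<-2\epsilon$. For $t\ge0$ let $H^t=G_{g_0+tg_1}(u)$ in $\Omega$, and $H^t=0$ elsewhere.

Outside $Z=\{u\le-2\epsilon\}$, the function $H^t$ does not depend on $t$. For some large $t_1$ we have $H^{t_1}\le K$. By (S1),
$$c(H^0)<b-2\delta,\qquad c(H^{t_1})>b+2\delta.$$

Let $P$ be a sufficiently $C^\infty$-small time-periodic perturbation, and let $0\le t\le t_1$. Then every non-degenerate capped orbit of $H^t+P$ with $\mu=n$ and action in $[b-\delta,b+\delta]$ avoids $Z$. Otherwise Lemma 6.2 would give a limit orbit in $Z$, and (6.4) would read $T\le2\pi n-\lambda\alpha$.

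Apply the theorems of Sard and Fubini to a finite dimensional family of perturbations. This gives such a $P$, with $\sup|P|<\delta$, for which $H^t+P$ is non-degenerate for almost every $t$. Fix one such value $t_0$.

By (S2), for almost every $t$ the number $c(H^t+P)$ either lies outside $[b-\delta,b+\delta]$ or is the action of an orbit avoiding $Z$. In the second case it is an action of $H^{t_0}+P$, and these form a countable set.

The function $t\mapsto c(H^t+P)$ is Lipschitz, so it maps the exceptional $t$ to a null set. Its values in $[b-\delta,b+\delta]$ therefore form a null set. But it starts below this interval and ends above it, which is a contradiction. ∎

**Proof of Theorem 6.1(b).** Each component of $X\setminus\Omega$ has non-empty boundary. So $u$ extends to a smooth function $f$ on $X$ which, outside $\overline\Omega$, is positive, Morse, and has no local minimum [Mi, Thm. 8.1].

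Choose $g_j$ as above, with $g_j=j$ on $(-\infty,-j^{-2}]$, and put
$$H_j=G_{g_j}(f)+f/j.$$
Then $H_j\to-\infty$ uniformly on compact subsets of $\Omega$, and $H_j\to0$ uniformly on $\{f\ge-j^{-2}\}$. By (S1), $c(H_j)\to c(\Omega)$, which is finite by (a).

Approximate $H_j$ by non-degenerate Hamiltonians and apply (S2) and Lemma 6.2. This gives an orbit $x_j$ of $H_j$ satisfying (6.3) with $\alpha=c(H_j)$.

Suppose $x_j$ lies in $X\setminus\Omega$ for infinitely many $j$. There $H_j=f/j$, so for large $j$ the orbit is a non-degenerate critical point, of Morse index $k\ge1$. The approximating orbits have index $n-k$ for their small discs. Their actual cappings therefore differ from these by spheres $A$ with $c_1(A)=k/2>0$. This is impossible if $\lambda=0$. If $\lambda\ne0$, then
$$c(H_j)=2\pi c_1(A)/\lambda+o(1).$$
For $\lambda<0$ this contradicts $c(\Omega)\ge0$. For $\lambda>0$ it contradicts $c(\Omega)<2\pi N/\lambda$.

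Hence $x_j\subset\Omega$ for large $j$. By (6.4), $g_j(u(x_j))$ is bounded, so $u(x_j)>-j^{-2}$ for large $j$. Thus $H_j(x_j)\to0$, and by (6.4) again the $x_j$ are periodic orbits of $V_u$ with bounded positive periods. A subsequence converges to a closed characteristic $\gamma\subset\partial\Omega$, which is contractible in $X$.

By (2.4),
$$\liminf\operatorname{Rot}(x_j)\ \ge\ \int_\gamma\Lambda_u\,dt\ =\ \int_\gamma\kappa\,ds.$$
So (6.3) gives (6.2). Finally, if $\omega(\pi_2X)$ is discrete, the set of areas of spanning discs passes to the limit in both approximations. This gives a disc of area $c(\Omega)$. ∎

**Example 6.3. (Equality).** Suppose $X$ has constant holomorphic sectional curvature. On an embedded geodesic ball about $p$, let $A$ be the Hamiltonian, vanishing at $p$, which generates the rotation about $p$ with period one. The orbit through $y$ has mean index $2n$ and bounds a disc of area $A(y)$.

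Since $V_A$ is Killing, $\operatorname{Hess}A$ commutes with $J$. So its trace on a Lagrangian plane is independent of the plane and constant along orbits. By (2.3), this trace equals $2\pi n-\lambda A$.

Let $\Omega=\{A<s\}$ with $\lambda s<2\pi n$, and define $u$ by $du=dA/(2\pi n-\lambda A)$. Then $\Lambda_u\equiv1$, and the right side of (6.1) equals $s$. Since $c_{HZ}(\Omega)\ge s$, equality holds in both (6.1) and (6.2).

A compact set $Y\subset X$ is **heavy** [EP] if $\lim_{k\to\infty}c(kH)/k\ge\min_Y(-H)$ for all autonomous $H$. A closed, relatively spin, weakly unobstructed Lagrangian submanifold with non-zero Floer cohomology is heavy [FOOO, Thm. 1.6].

**Corollary 6.4.** *A domain in $X$ with a strictly Lag-psh defining function contains no heavy set. In particular, it contains no Lagrangian submanifold of the kind just described.*

**Proof.** Suppose $Y\subset\Omega$ is heavy. Take $H\le0$ supported in $\Omega$ with $H=-1$ on $Y$. Then $c(kH)$ is unbounded, contrary to (6.1). ∎

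This too is sharp. In $\mathbf{CP}^n$, the limiting sphere $\{A=2\pi n/\lambda\}$ of Example 6.3 contains the Clifford torus, which is both heavy and minimal.

## 7. Lagrangian Convex Domains in $\mathbf C^n$.

A bounded domain in $\mathbf C^n$ embeds in a large flat torus. There Theorem 6.1 applies with $\lambda=0$ and $\pi_2X=0$.

**THEOREM 7.1.** *Let $\Omega\subset\mathbf C^n$ be a domain with strictly Lagrangian convex boundary. Then $\partial\Omega$ carries a closed characteristic $\gamma$ which encloses symplectic area at least $c_{HZ}(\Omega)$ and satisfies*
$$\int_\gamma\kappa\,ds\le2\pi n.$$

**Proof.** By [HL, Thm. 10.7], a domain in $\mathbf C^n$ with strictly Lagrangian convex boundary has a strictly Lag-psh defining function. Scale it so that $\Lambda_u\ge1$, and apply Theorem 6.1(b). ∎

In particular, $\partial\Omega$ carries a closed characteristic whenever the sum of its $n$ smallest principal curvatures is everywhere positive.

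A sphere of radius $R$ has $\kappa=n/R$, and we now compare with it.

**THEOREM 7.2.** *Suppose $\kappa\ge n/R$ on $\partial\Omega$, and let $r$ be the inradius of $\Omega$. Then $\partial\Omega$ carries a closed characteristic of length at most $2\pi R$, and*
$$c_{HZ}(\Omega)\ \le\ \pi r(2R-r)\ \le\ \pi R^2.$$
*Moreover, $c_{HZ}(\Omega)=\pi R^2$ if and only if $\Omega$ is a round ball of radius $R$.*

**Proof.** The length bound follows from Theorem 7.1. At a point where a largest inscribed ball touches $\partial\Omega$, all principal curvatures are at most $1/r$. Hence $r\le R$.

Suppose $r<R$. Take $u$ from Lemma 5.2(ii), and put
$$v=\frac{(R+u)^2-R^2}{2n}.$$
As $\epsilon\to0$,
$$\Lambda_v=\frac{R+u}{n}\,\Lambda_u\ge1-o(1),\qquad-\min v\to\frac{r(2R-r)}{2n}.$$
Theorem 6.1(a) now gives $c_{HZ}(\Omega)\le\pi r(2R-r)<\pi R^2$.

Suppose $r=R$, and let $B\subset\Omega$ be a ball of radius $R$. Let $\nu$ be the normal of $\partial\Omega$, let $II$ be its inward second fundamental form, and let $\mathcal H$ be its complex tangent space. For a Lagrangian plane $W_0\subset\mathcal H$, both $\mathbf RJ\nu\oplus W_0$ and $\mathbf RJ\nu\oplus JW_0$ are tangential Lagrangian planes. Averaging their traces gives
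$$II(J\nu,J\nu)+\tfrac12\operatorname{tr}_{\mathcal H}II\ \ge\ n/R.$$
The left side is an elliptic quasilinear operator on hypersurfaces, and $\partial B$ satisfies the same relation with equality. By Hopf's strong maximum principle, the non-empty closed set $\partial B\cap\partial\Omega$ is open in $\partial B$. Therefore $\Omega=B$, and $c_{HZ}(B)=\pi R^2$ by [HZ]. ∎

We finish with two examples, for $n\ge2$. Write $z=(z',z_n)$. The Hessian of $|z_n|^2$ has trace $2$ on every Lagrangian plane.

**Example 7.3. (Large volume).** For $0<\epsilon\le1$, the ellipsoid $\{|z_n|^2+\epsilon|z'|^2<1\}$ has $\kappa\ge1$. Its volume tends to infinity as $\epsilon\to0$. So Theorem 7.2 does not follow from a bound on volume or diameter.

**Example 7.4. (Not of contact type).** Choose a smooth function $\psi(s)$ which is positive on $[0,1)$ and negative on $(1,\infty)$, with $\psi'(1)<0$. Arrange that $\psi-s\psi'$ changes sign on $[0,1]$. For small $\epsilon$, the function
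$$u=|z_n|^2-\epsilon\,\psi(|z'|^2)$$
is a strictly Lag-psh defining function for a domain whose boundary is a $(2n-1)$-sphere.

The flow of $u$ preserves $s=|z'|^2$. On $\partial\Omega$, the radial primitive of $\omega$ takes the value $\epsilon(\psi-s\psi')$ on $V_u$. Any other primitive on $\partial\Omega$ differs from this one by an exact form, so it has the same time averages along orbits. These averages take both signs, so every primitive vanishes on $V_u$ somewhere. Hence $\partial\Omega$ is strictly Lagrangian convex but not of contact type.
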